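# The comparison map for semisimple Lie groups is always surjective, but not always injective

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a connected semisimple Lie group with finite centre. The isomorphism conjecture predicts that the comparison map $H^*_{cb}(G;\mathbb R)\to H^*_c(G;\mathbb R)$ is bijective. We prove that it is always surjective, which answers the cohomological form of a question asked by Dupont in 1979. We prove that it is bijective in all degrees when $G$ has real rank one. We disprove the conjecture in general: injectivity fails for $\mathrm{SL}_3(\mathbb C)$ and for every classical simple group of real rank at least three.

## 1. Introduction

Throughout, a *semisimple group* is a connected semisimple real Lie group with finite centre, and coefficients are trivial and real. The continuous cohomology $H^*_c(G)$ is computed by the continuous $G$-invariant functions on $G^{*+1}$. The bounded ones compute $H^*_{cb}(G)$. A class is *bounded* if it lies in the image of the comparison map
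$$H^*_{cb}(G)\longrightarrow H^*_c(G).$$
Dupont [Du] asked whether every class is bounded. Monod [M2, Problem A] asked whether the comparison map is an isomorphism. This has become known as the isomorphism conjecture. Bucher, Burger and Iozzi [BBI] verified it for $\mathrm{SL}_n(\mathbb C)$ in degree three.

**Previous results.** Boundedness was known in the following cases:

- in degree two [Du];
- for characteristic classes [Gr, HO1], which gives surjectivity for Hermitian groups;
- in top degree [Sa, LS, Bu], and for most groups in a range below it [LW];
- for Borel classes of low degree, through polylogarithm formulas [Go1, BBI, CGR].

Injectivity was known in degree two [BM], and in degree three for several families (see [BBI, Pi, DM, BS]). In degree four it was known for $\mathrm{SL}_2(\mathbb R)$ [HO2], for $\mathrm{SO}_0(n,1)$ [BS], and for $\mathrm{Sp}_{2n}(\mathbb C)$ and $\mathrm{SO}_{2n+1}(\mathbb C)$ [GCQ]. The non-archimedean analogue of the conjecture holds [BuM, M3]. To our knowledge, the full conjecture had not been decided for any noncompact semisimple Lie group.

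**New results.**

**Theorem A.** *For every semisimple group, the comparison map is surjective in all degrees. In particular, all Borel classes of $\mathrm{SL}_n(\mathbb C)$ are bounded.*

**Theorem B.** *The comparison map is not injective:*

1. *for $\mathrm{SL}_n(\mathbb C)$ with $n\ge3$, in each of the degrees $5,7,\dots,2n-1$;*
2. *for $\mathrm{SU}(p,q)$ with $p,q\ge2$, in degree $5$;*
3. *for every classical simple group of real rank at least $3$, in degree $7$.*

**Theorem C.** *For every semisimple group of real rank one, the comparison map is an isomorphism in all degrees.*

Theorem A gives a Milnor–Wood inequality for every continuous cohomology class. Theorem B passes to lattices, because restriction to a lattice is injective in bounded cohomology [M1]. For example, $H^7_b(\mathrm{SL}_n(\mathbb Z))\to H^7(\mathrm{SL}_n(\mathbb Z))$ has nonzero kernel for all $n\ge4$. Theorem C shows that $H^*_{cb}(\mathrm{SL}_2(\mathbb R))$ is spanned by $1$ and the Euler class, and $H^*_{cb}(\mathrm{SL}_2(\mathbb C))$ by $1$ and the volume class.

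We do not decide injectivity for the remaining simple groups, such as $\mathrm{SL}_3(\mathbb R)$. Nor do we address Dupont's stronger question, whether the particular cocycles defined by geodesic simplices are bounded.

Theorems A and B rest on one estimate (§2) for affine simplices in the cone of positive matrices. Such simplices were used earlier by Savage [Sa] and Hamida [Ha]. Section 5 gives a short, independent disproof of the conjecture using the dilogarithm. The proof of Theorem C (§6) is inspired by the aligned chains that Bucher and Monod [BuM] introduced for trees.

**Standard facts** [BW, M1, Bo1]. Neither cohomology changes when $G$ is divided by a compact normal subgroup. By van Est's theorem, $H_c^*(G)$ is the algebra of invariant forms on the symmetric space. It is therefore finite dimensional and isomorphic to the cohomology of the compact dual. Cocompact lattices exist, and restriction to one is injective on $H_c^*(G)$.

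Chains are finite linear combinations of tuples, with the $\ell^1$-norm. For a self-map $\phi$ of the vertex set, the prism operator
$$P_\phi(x_0,\dots,x_k)=\sum_j(-1)^j(x_0,\dots,x_j,\phi x_j,\dots,\phi x_k)$$
satisfies $\partial P_\phi+P_\phi\partial=\phi-\mathrm{id}$.

## 2. An estimate on affine simplices

Let $\mathcal P_n$ be the convex cone of positive definite Hermitian $n\times n$ matrices. The group $\mathrm{GL}_n(\mathbb C)$ acts on it by $g\cdot h=ghg^*$. Fix $I=\{0,\dots,p\}$ and $h_0,\dots,h_p\in\mathcal P_n$. In §§2–4, the letter $C$ denotes constants that depend on dimensions and exponents, **but not on the matrices $h_i$**.

For $s\in\mathbb R^I$ put
$$h=\sum_ie^{s_i}h_i,\qquad L=\log\det h,\qquad A_i=e^{s_i}h^{-1/2}h_ih^{-1/2},\qquad w_{ij}=\operatorname{tr}(A_iA_j)\quad(i\ne j).$$
The $A_i$ are positive definite with sum $1$, so $0<w_{ij}\le n$. A *cut* is a nonempty proper subset $J\subset I$. Its weight is
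$$q_J=q_{I\setminus J}=\sum_{i\in J,\ j\notin J}w_{ij}.$$
For $J\subseteq I$, write $\partial_J$ and $\iota_J$ for differentiation and contraction along the indicator vector $\mathbf 1_J$. Norms of forms are Euclidean norms on $\mathbb R^I$.

Write each $h_i$ as a sum of positive rank one matrices. The Cauchy–Binet formula gives
$$\det h=\sum_{\alpha\in\mathcal A}c_\alpha e^{\langle\alpha,s\rangle},\qquad c_\alpha\ge0,\qquad \mathcal A=\Big\{\alpha\in\mathbb Z_{\ge0}^I:\sum\alpha_i=n\Big\}.$$
Thus $\pi_\alpha(s)=c_\alpha e^{\langle\alpha,s\rangle}/\det h$ is a probability distribution on the fixed finite set $\mathcal A$, and the derivatives of $L$ are its cumulants. Direct differentiation gives $\partial_iL=\operatorname{tr}A_i$, $\partial_IL=n$, and $\partial_i\partial_jL=-w_{ij}$ for $i\ne j$. Hence, for $u\in\mathbb R^I$,
$$\operatorname{Var}\langle\alpha,u\rangle=\partial_u^2L=\sum_{i<j}w_{ij}(u_i-u_j)^2. \tag{1}$$

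The first and second derivatives of $w_{ij}$ are cumulants, so they are bounded by $C$. With $\bar\alpha=\alpha-\mathbb E\alpha$, formula (1) and Cauchy–Schwarz give the finer bound
$$|\partial_Jw_{ij}|=\big|\mathbb E\big[\bar\alpha_i\bar\alpha_j\langle\bar\alpha,\mathbf 1_J\rangle\big]\big|\le Cq_J^{1/2}. \tag{2}$$

Call a form on $\mathbb R^I$ *basic* if it is killed by $\iota_I$ and invariant under translation along $\mathbf 1_I$. Basic forms are forms on $V_I=\mathbb R^I/\mathbb R\mathbf 1_I$. We give $V_I$ the Lebesgue measure in the coordinates $s_i-s_0$. The section $\sum e^{s_i}=1$ identifies $V_I$ with the open standard simplex, with coordinates $t_i=e^{s_i}$, and orients it.

**Lemma 2.1.** *Let $\kappa>0$. Let $\xi$ be a continuous basic $p$-form with $|\iota_J\xi|\le q_J^\kappa$ for every cut with $|J|\le|I|/2$. Then $\int_{V_I}|\xi|\le C$.*

*Proof.* Write $\xi=f\,\iota_I(ds_0\wedge\dots\wedge ds_p)$. For every cut, some coefficient of $\iota_J\xi$ equals $\pm f$. So $|f|\le\min_Jq_J^\kappa$, where the minimum is over all cuts.

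For an affinely independent set $\Sigma=\{\alpha^0,\dots,\alpha^p\}\subset\mathcal A$, let $\mu_\Sigma=\min_{\alpha\in\Sigma}\pi_\alpha$. Put $\mu=\max_\Sigma\mu_\Sigma$ and fix $s$. The set $\{\alpha:\pi_\alpha>\mu\}$ contains no such $\Sigma$. Hence $\langle\cdot,u\rangle$ is constant on it for some $u\notin\mathbb R\mathbf 1_I$.

Normalize $u$ so that $\min u_i=0$ and $\max u_i=1$. Then $\operatorname{Var}\langle\alpha,u\rangle\le C\mu$. The values $u_i$ have a gap of length at least $1/p$. By (1), the cut defined by this gap has $q_J\le C\mu$. Therefore
$$|f|\le C\sum_\Sigma\mu_\Sigma^\kappa .$$

If some $c_{\alpha^j}$ vanishes, then $\mu_\Sigma=0$. Otherwise the functions $y_j=\log(\pi_{\alpha^j}/\pi_{\alpha^0})$, $1\le j\le p$, are affine coordinates on $V_I$ whose Jacobian is a nonzero integer. Since all $\pi_\alpha\le1$, we have $\mu_\Sigma\le e^{-\max|y_j|}$. Thus
$$\int_{V_I}\mu_\Sigma^\kappa\le\int_{\mathbb R^p}e^{-\kappa\max|y_j|}\,dy\le C.\qquad\square$$

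Fix an odd integer $m\ge3$. The *Borel form*
$$\Omega=(\sqrt{-1})^{(m-1)/2}\operatorname{tr}\big((h^{-1}dh)^m\big)$$
is a real, closed, invariant form on $\mathcal P_n$. Let $\omega=\sum_{|S|=m}\omega_S\,ds_S$ be its pullback to $\mathbb R^I$. It is basic, because $\iota_I(h^{-1}dh)=1$ and the trace of a positive even power of a matrix of $1$-forms vanishes.

Up to a scalar of modulus one, $\omega_S$ is the alternating sum of the traces $\operatorname{tr}(A_{i_1}\cdots A_{i_m})$ over the orderings of $S$. The Hilbert–Schmidt norm of $A_i^{1/2}A_j^{1/2}$ is $w_{ij}^{1/2}$. Hence
$$|\operatorname{tr}(A_{i_1}\cdots A_{i_m})|\le\big(w_{i_1i_2}w_{i_2i_3}\cdots w_{i_mi_1}\big)^{1/2}. \tag{3}$$

**Lemma 2.2.** *Let $J$ be a cut with $|J|\le m$. Then $|\omega_S|\le Cq_J^{1/2}$ whenever $S$ meets $J$. In particular, $|\iota_J\omega|\le Cq_J^{1/2}$.*

*Proof.* If $S$ meets both $J$ and its complement, every cycle in (3) crosses the cut, and the bound follows. Otherwise $S=J$. Choose $i\in S$. The identity $\iota_I\omega=0$ expresses $\omega_S$ as a signed sum of the coefficients $\omega_{(S\setminus i)\cup l}$ with $l\notin S$. The first case applies to these. $\square$

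## 3. Proof of Theorem A

Integration over affine simplices is an equivariant morphism from the de Rham resolution on $\mathcal P_n$ to the homogeneous resolution. It therefore induces the van Est isomorphism. So the Borel class $\beta_m\in H_c^m(\mathrm{GL}_n(\mathbb C))$ is represented by
$$(g_0,\dots,g_m)\longmapsto\int_{[g_0g_0^*,\dots,g_mg_m^*]}\Omega=\int_{V_I}\omega .$$
Lemmas 2.1 and 2.2, with $p=m$, show that this cocycle is bounded. Thus **every Borel class is bounded**.

Now let $G$ be semisimple. We may assume that $G$ has no compact factors and lies in its simply connected complexification. Let $K$ be a maximal compact subgroup, $U\supset K$ the compact form, $\sigma$ the Cartan involution, and $\mathrm{pr}:U\to U/K$ the projection. Let $\mathcal K\subset H^*(U/K)\cong H_c^*(G)$ be the image of $H^*(BK)$. We use three known results.

- **Gromov, Hartnick–Ott** [HO1, Theorem 2 and §2]. The subalgebra $\mathcal K$ consists of bounded classes.
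- **Cartan** [GHV, Chapters X–XI; HO1, §2]. There is an algebra isomorphism $H^*(U/K)\cong\mathcal K\otimes\Lambda Q$, where $Q$ is a graded space of primitive classes of $U$. Under it, $\mathrm{pr}^*$ is the projection onto $\Lambda Q$.
- **Chevalley** [Bou, VIII, §8]. The invariant polynomials on the complexified Lie algebra are spanned by the functions $\operatorname{tr}(d\rho(Y)^k)$, for finite dimensional representations $\rho$. By transgression [GHV, Chapter VI], the primitive classes of $U$ are spanned over $\mathbb C$ by the forms $\tau_{\rho,m}=\operatorname{tr}((\rho^{-1}d\rho)^m)$, with $m\ge3$ odd.

Consider the map $j:U/K\to U$ given by $j(uK)=u\sigma(u)^{-1}$. The involution $\sigma$ acts on invariant $k$-forms on $U/K$ by $(-1)^k$. Elements $x\in Q$ have odd degree and come from $U/K$, so $\sigma^*x=-x$. Since $x$ is primitive,
$$\mathrm{pr}^*j^*x=x-\sigma^*x=2x.$$
By Cartan's theorem and induction on the degree, $\mathcal K$ and $j^*Q$ generate $H^*(U/K)$.

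At the base point, $j^*\tau_{\rho,m}$ is a nonzero constant times the alternation of $\operatorname{tr}(d\rho(Y_1)\cdots d\rho(Y_m))$. The same formula describes the pullback of $\Omega$ under $gK\mapsto\rho(g)\rho(g)^*$, where $\rho$ is taken unitary on $U$. So $j^*\tau_{\rho,m}$ corresponds to a multiple of the bounded class $\rho^*\beta_m$.

Bounded classes form a subalgebra, and this subalgebra contains $\mathcal K$ and $j^*Q$. It is therefore all of $H_c^*(G)$. $\square$

## 4. Proof of Theorem B

We construct an invariant cochain $b$ of degree $m+1$ whose coboundary is bounded. We then show that $b$ is unbounded on a family of cycles of bounded norm.

### 4.1. A cochain with bounded coboundary

Let $|I|$ be $m+2$ or $m+3$. Define
$$\nu_i=\sum_{\substack{j<k\\ j,k\ne i}}w_{ij}w_{ik},\qquad \nu=\sum_i\nu_i,\qquad\lambda_i=\frac{\nu_i}{\nu},\qquad\theta=\sum_i\lambda_i\,ds_i,$$
and put
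$$\eta=\Big(\theta-\frac1n\,dL\Big)\wedge\omega .$$
Since $\iota_I\theta=1$, the smooth form $\eta$ is basic. Its differential is $d\eta=d\theta\wedge\omega$.

**Lemma 4.1.** *For every cut with $|J|\le|I|/2$,*
$$|\iota_J(\theta\wedge\omega)|\le Cq_J^{1/2},\qquad|\iota_J\,d\eta|\le Cq_J^{1/6}.$$

*Proof.* In (3), the product of the weights of two consecutive edges is at most $\nu$. Hence $|\omega|\le C\nu^{m/4}$. Since $m\ge3$ and $\nu\le C$, we get
$$|\omega|\le C\nu^{3/4},\qquad\lambda_i|\omega|\le C\nu_i^{3/4}. \tag{4}$$
Each $\nu_i$ is nonnegative on all of $\mathbb R^I$ and has second derivatives bounded by $C$. Taylor's formula then gives $|d\nu_i|\le C\nu_i^{1/2}$. Together with (2), this yields
$$|d\lambda_i|\le C\nu_i^{1/2}/\nu\le C\nu^{-1/2},\qquad|\partial_J\lambda_i|\le Cq_J^{1/2}/\nu. \tag{5}$$

We have $|J|\le(m+3)/2\le m$, so Lemma 2.2 and (5) give
$$|\theta\wedge\iota_J\omega|\le Cq_J^{1/2},\qquad|d\theta\wedge\iota_J\omega|\le Cq_J^{1/2}\nu^{-1/2}.$$
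We claim that $(\iota_J\theta)\,\omega$ and $(\iota_Jd\theta)\wedge\omega$ satisfy the same respective bounds.

If $|J|\ge3$, then $|I\setminus J|\le m$. Applying Lemma 2.2 to both sides of the cut gives $|\omega|\le Cq_J^{1/2}$, and the claim follows.

If $|J|\le2$ and $i\in J$, every term of $\nu_i$ contains an edge crossing the cut. So $\nu_i\le Cq_J$, and the first bound follows from (4). By (5),
$$|\iota_Jd\theta|=\Big|\sum_{i\in I}(\partial_J\lambda_i)\,ds_i-\sum_{i\in J}d\lambda_i\Big|\le Cq_J^{1/2}/\nu .$$
The second bound now follows from (4) as well.

This proves the first assertion of the lemma, and also $|\iota_Jd\eta|\le Cq_J^{1/2}\nu^{-1/2}$. On the other hand, (4) and (5) give $|d\eta|\le C\nu^{1/4}$. Combining these,
$$|\iota_Jd\eta|\le C\big(q_J^{1/2}\nu^{-1/2}\big)^{1/3}\big(\nu^{1/4}\big)^{2/3}=Cq_J^{1/6}.\qquad\square$$

**Proposition 4.2.** *The formula $b(h_0,\dots,h_{m+1})=\int_{V_I}\eta$ defines a continuous $\mathrm{GL}_n(\mathbb C)$-invariant cochain on $\mathcal P_n$. It is unchanged when any one $h_i$ is multiplied by a positive scalar. Its coboundary $\delta b$ is bounded.*

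*Proof.* We first check convergence. In this proof, $O(\cdot)$ need only be uniform for the $h_i$ in a compact set.

On the standard simplex, $A_i=O(t_i)$ and $\nu_i=O(t_i^2)$. For $|S|=m+1$, the coefficient $\eta_S$ is a signed sum of the terms
$$(\lambda_i-\operatorname{tr}A_i/n)\,\omega_{S\setminus i},\qquad i\in S.$$
Such a term is $O(t_j)$ for each $j\in S\setminus i$. By (4) it is also $O(t_i)$. Hence
$$\eta_S=O\big(\min_{i\in S}t_i\big). \tag{6}$$

Let $|I|=m+2$. The restriction of $ds_{I\setminus l}$ to the simplex is $\pm t_l$ times the Lebesgue form of $V_I$. So $\eta$ has density $O(\min_{i\in I}t_i)$. This is integrable, because $\min t_i\le e^{-(\max s_i-\min s_i)}$. By dominated convergence, $b$ is well defined and continuous.

The quantities $w_{ij}$, $dL$ and $\omega$ are invariant under $\mathrm{GL}_n(\mathbb C)$. Rescaling one $h_i$ only translates $s$. This proves both invariance statements.

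Now let $|I|=m+3$. Apply Stokes' theorem on the part of the simplex where all $t_i\ge\varepsilon$. On the face $t_j=\varepsilon$ we have $ds_j=0$, and the other coordinates are $(1-\varepsilon)t'$, with $t'$ in the standard simplex on $I\setminus j$. As $\varepsilon\to0$, the restriction of $\eta$ converges pointwise to the form associated with the tuple that omits $h_j$. By (6), the convergence is dominated as above. Lemmas 4.1 and 2.1 give $\int_{V_I}|d\eta|\le C$. Therefore
$$|\delta b(h_0,\dots,h_{m+2})|=\Big|\int_{V_I}d\eta\Big|\le C.\qquad\square$$

### 4.2. Block diagonal matrices

On the convex set of block diagonal matrices $h=\bigoplus_kh^k$, with blocks of sizes $n_k$, put
$$\chi_k(h)=\frac1{n_k}\log\det h^k-\frac1n\log\det h .$$
A superscript $k$ denotes an object formed from the $k$-th block.

**Lemma 4.3.** *For block diagonal $h_0,\dots,h_{m+1}$,*
$$\Big|\,b(h_0,\dots,h_{m+1})-\sum_kb(h_0^k,\dots,h_{m+1}^k)-\sum_k\int_{[h_0,\dots,h_{m+1}]}d(\chi_k\Omega^k)\Big|\le C.$$

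*Proof.* We have $\omega=\sum_k\omega^k$ and $q_J=\sum_kq_J^k$. The quantity to be bounded is the integral of the basic form
$$\eta-\sum_k\eta^k-\sum_kd\chi_k\wedge\omega^k=\theta\wedge\omega-\sum_k\theta^k\wedge\omega^k .$$
Apply the first estimate of Lemma 4.1 to each term on the right, and then Lemma 2.1. $\square$

### 4.3. Nontriviality

**Proposition 4.4.** *Let $G$ and $H$ be semisimple. Let $\rho:G\to\mathrm{SL}_n(\mathbb C)$ and $\phi:H\times\mathbb R\to G$ be continuous homomorphisms such that*
$$\rho\phi(g,T)=\bigoplus_ke^{a_kT}\rho_k(g),\qquad a_k\in\mathbb R.$$
*Suppose that $\gamma=\sum_ka_k\,\rho_k^*\beta_m$ is nonzero in $H_c^m(H)$. Then the comparison map of $G$ is not injective in degree $m+2$.*

*Proof.* Pull $b$ back to $G$ by $g\mapsto\rho(g)\rho(g)^*$. The class $[\delta b]\in H_{cb}^{m+2}(G)$ lies in the kernel of the comparison map. Suppose that it is zero. Then $b$ is a bounded cochain plus a continuous cocycle. By Theorem A, $b$ is a bounded cochain plus the coboundary of an invariant cochain. Consequently, $b$ is bounded on every norm-bounded family of chains that are cycles in the $G$-coinvariants.

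The class $\gamma$ is nonzero on a cocompact lattice of $H$. So there is an $m$-chain $z$ on $H$ that is a cycle in the $H$-coinvariants and has $\gamma(z)\ne0$. Let $P_T$ be the prism operator for multiplication by the central element $(e,T)$ of $H\times\mathbb R$. Then $P_Tz$ is a cycle in the $(H\times\mathbb R)$-coinvariants, of norm at most $(m+1)\|z\|_1$.

We evaluate $b$ on $\phi(P_Tz)$ using Lemma 4.3. The terms $b(h_0^k,\dots,h_{m+1}^k)$ do not depend on $T$, by scale invariance. The form $\chi_k\Omega^k$ is $H$-invariant, since $\det\rho_k=1$. The element $(e,T)$ preserves $\Omega^k$ and adds $2a_kT$ to $\chi_k$. Stokes' theorem and the prism identity give
$$\int_{P_Tz}d(\chi_k\Omega^k)=\int_{(e,T)z}\chi_k\Omega^k-\int_z\chi_k\Omega^k=2a_kT\int_z\Omega^k .$$
Hence $b(\phi(P_Tz))=2T\gamma(z)+O(1)$ as $T\to\infty$. This is a contradiction. $\square$

*Proof of Theorem B.* Recall that $\beta_m$ is nonzero on $\mathrm{SL}_k(\mathbb C)$ for odd $3\le m\le2k-1$, and that $\beta_5$ is nonzero on $\mathrm{SL}_3(\mathbb R)$ [Bo2]. The automorphism $g\mapsto(g^*)^{-1}$ induces $h\mapsto h^{-1}$ on $\mathcal P_k$, so it changes the sign of $\beta_m$.

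(1) Take $H=\mathrm{SL}_{n-1}(\mathbb C)$ and $\phi(g,T)=e^Tg\oplus e^{-(n-1)T}$. Then $\gamma=\beta_m$, which is nonzero for odd $3\le m\le2n-3$.

(2) Take $H=\mathrm{SL}_2(\mathbb C)$ and $m=3$. Using a dual pair of isotropic planes, define
$$\phi(g,T)=e^Tg\oplus e^{-T}(g^*)^{-1}\oplus1. \tag{7}$$
For the standard representation, $\gamma=2\beta_3\ne0$.

(3) Up to finite covers, $G$ is either $\mathrm{SL}_d(\mathbb K)$ with $d\ge4$, or the connected special isometry group of a form of Witt index at least $3$ on $\mathbb K^d$. Here $\mathbb K\in\{\mathbb R,\mathbb C,\mathbb H\}$. Take $H=\mathrm{SL}_3(\mathbb R)$ and $m=5$. In the first case use $\phi(g,T)=e^Tg\oplus e^{-3T}\oplus1$. In the second case use (7) on a dual pair of isotropic $3$-spaces. Let $\rho$ be the complexification of the real representation $\mathbb K^d$. In both cases $\gamma$ is a positive multiple of $\beta_5$. $\square$

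## 5. An explicit counterexample for $\mathrm{SL}_3(\mathbb C)$

This section is independent of §§2–4. Let $D$ be the Bloch–Wigner dilogarithm. For generic vectors in $\mathbb C^3$, write $[ijk]=\det(v_i,v_j,v_k)$ and $\ell_{ijk}=\log|[ijk]|$. Put
$$R=\frac{[124][235][316]}{[125][236][314]},\qquad c(v_1,\dots,v_6)=\operatorname{Alt}\big(D(R)\log|R|\big),$$
where $\operatorname{Alt}$ is the signed sum over $S_6$. The function $D(z)\log|z|$ is bounded, so $c$ is bounded.

For a function $F$ of vectors, set $\tilde F(g_0,g_1,\dots)=\mathbb E\,F(g_0u_0,g_1u_1,\dots)$, where the $u_i$ are independent standard Gaussian vectors. The functions used below are dominated by a constant plus sums of terms $|\ell_{ijk}|$, up to a constant factor. Their averages are therefore finite and continuous.

**Theorem 5.1.** *The function $\tilde c$ is a cocycle. It represents a nonzero element of the kernel of $H^5_{cb}(\mathrm{SL}_3(\mathbb C))\to H^5_c(\mathrm{SL}_3(\mathbb C))$.*

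*Proof.* Let
$$V(a|bcxy)=D\Big(\frac{[abx][acy]}{[aby][acx]}\Big).$$
This is the signed ideal volume of four points projected from $v_a$, and it is alternating in $b,c,x,y$. Five generic points lie on a conic, so the five-term relation gives
$$\sum_{i=0}^4(-1)^iV(i|0\dots\hat\imath\dots4)=0. \tag{8}$$
Define the $\mathrm{SL}_3(\mathbb C)$-invariant function
$$f(v_0,\dots,v_4)=\sum_{i=0}^4(-1)^iV(i|0\dots\hat\imath\dots4)\sum_{S\ni i,\ |S|=3}\ell_S .$$

*Step 1: $c=30\,\delta f$.* This identity is essentially due to Goncharov [Go1, Go2]. We include a proof. Let $E_{ij}=\operatorname{sgn}(j,i,k,l,r,s)\,V(i|klrs)$, where $k,l,r,s$ are the remaining indices in $\{1,\dots,6\}$. Then
$$\delta f=\sum_S\ell_S\sum_{i\in S,\,j\notin S}E_{ij}=-\sum_S\ell_S\sum_{i,j\notin S,\ i\ne j}E_{ij},$$
where the second equality follows from (8). Counting permutations gives
$$\operatorname{Alt}(E_{26}\ell_{124})=4\,\delta f,\qquad\operatorname{Alt}(E_{35}\ell_{124})=-6\,\delta f.$$

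Let $x$ and $y$ be the cross-ratios that occur in $E_{26}=V(2|1345)$ and $E_{35}=V(3|1246)$. Let $R'$ be $R$ with $1$ and $4$ interchanged. The Plücker relations give
$$\frac xy=R,\qquad\frac{1-x}{1-y}=Q:=\frac{[245][316]}{[215][346]},\qquad\frac{1-x^{-1}}{1-y^{-1}}=\frac1{R'} .$$
The five-term relation for $x$ and $y$ therefore reads
$$D(R)-D(R')=E_{26}-E_{35}+D(Q).$$
Multiply by $\ell_{124}$ and alternate. The last term disappears, because it is symmetric in $3$ and $6$. We obtain $2\operatorname{Alt}(D(R)\ell_{124})=10\,\delta f$.

The even permutations $(123)(456)$ and $(12)(45)$ send $R$ to $R$ and to $1/R$ respectively. Together they permute its six brackets transitively. Hence $c=6\operatorname{Alt}(D(R)\ell_{124})=30\,\delta f$. So $\tilde c$ is a bounded cocycle that is trivial in $H^5_c$.

*Step 2: nontriviality.* By (8),
$$f(tv_0,v_1,\dots,v_4)=f(v_0,\dots,v_4)+3\log|t|\;V(0|1234). \tag{9}$$
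Put $k(v_1,\dots,v_4)=f(e_3,v_1,\dots,v_4)$. Since $\delta f$ is bounded, so is $\tilde f-\delta\tilde k$. The cochain $\tilde k$ is invariant under the upper left subgroup $H=\mathrm{SL}_2(\mathbb C)$.

Let $z$ be a $3$-chain on $H$ that represents the fundamental class of a closed hyperbolic $3$-manifold. Let $v\ne0$ be its signed volume. The element $a=\operatorname{diag}(e^T,e^T,e^{-2T})$ centralizes $H$. Let $P_T$ be the prism operator for right multiplication by $a$. By (9),
$$\tilde f(P_Tz)=\tilde k(az)-\tilde k(z)+O(1)=6Tv+O(1).$$
The chains $P_Tz$ are cycles in the $\mathrm{SL}_3(\mathbb C)$-coinvariants and have bounded norm. So $\tilde f$ is not a bounded cochain plus the coboundary of an invariant cochain. Since $H_c^4(\mathrm{SL}_3(\mathbb C))=H^4(\mathrm{SU}(3))=0$, it follows that $\delta\tilde f$ has no bounded invariant continuous primitive. $\square$

## 6. Proof of Theorem C

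By Theorem A, only injectivity remains. It is trivial in degrees $0$ and $1$, so fix a degree $n\ge2$. Constants $C$ now depend only on $G$ and $n$.

Scale the symmetric space $X=G/K$ so that it is CAT($-1$), and let $o=eK$. Metric notions for tuples in $G$ refer to their images in $X$. We give $X^{k+1}$ the maximum metric. A tuple is *aligned* if it lies on a geodesic line.

We first normalize a cocycle in the kernel so that it vanishes on aligned tuples and has primitives of polynomial size. We then replace each simplex by a bounded number of simplices that are either small or exponentially close to aligned ones. The exponential gain outweighs the polynomial loss.

### 6.1. Normalization

Let $\mathcal B^k$ be the Banach space of everywhere defined, bounded, invariant Borel functions on $G^{k+1}$, with the supremum norm $\|\cdot\|$. For a function $f$ on $X^{k+1}$ or $\mathbb R^{k+1}$ and $R\le\infty$, let $|f|_R$ be the sum of its supremum norm and its Lipschitz constant on the set of tuples of diameter at most $R$.

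Choose a smooth left $K$-invariant probability density on $G$, supported in $\{u:d(uo,o)\le1\}$. For independent samples $u_i$, put
$$Mf(g_0,\dots,g_k)=\mathbb E\,f(g_0u_0,\dots,g_ku_k).$$
Then $M$ is a cochain map with values in continuous cochains on $X$, and $|Mf|_\infty\le C\|f\|$. Likewise, $|Mf|_3$ is at most $C$ times the supremum of $|f|$ on tuples of diameter at most $5$.

Averaging the prism operator gives a bounded homotopy between $M$ and the identity, which preserves continuous cochains. In particular, a continuous bounded cocycle that lies in $\delta\mathcal B^{n-1}$ is zero in $H^n_{cb}(G)$.

Let $E$ be the space of cocycles $c\in\mathcal B^n$ such that $[Mc]=0$ in $H_c^n(G)$. It contains $\delta\mathcal B^{n-1}$. It suffices to prove the following.

**Proposition 6.1.** *For every $c\in E$ there is $b\in\mathcal B^{n-1}$ with $\|b\|\le C\|c\|$ and $\|c-\delta b\|\le\frac12\|c\|$.*

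Indeed, iterating and summing a geometric series gives $E=\delta\mathcal B^{n-1}$, which implies injectivity.

In rank one, $G$ acts transitively on unit speed geodesics $\mathbb R\to X$. So an invariant cochain $f$ on $X$ restricts to a well defined $\mathrm{Isom}(\mathbb R)$-invariant cochain $f_{\mathbb R}$ on $\mathbb R$.

**Lemma 6.2.** *Let $a$ be an alternating $\mathrm{Isom}(\mathbb R)$-invariant cochain on $\mathbb R$ with $|a|_\infty<\infty$. Then $a=\hat a_{\mathbb R}$ for an alternating invariant cochain $\hat a$ on $X$ with $|\hat a|_\infty\le4|a|_\infty$.*

*Proof.* Consider two aligned tuples at distance $\varepsilon$, with parameters $t$ and $t'$ on their lines. Their mutual distances differ by at most $2\varepsilon$. Reparametrize so that $0=t_i\le t_l\le t_j$ for all $l$, and $0=t'_i\le t'_j$. If $t_l'\ge0$, then $|t_l-t_l'|\le2\varepsilon$. If $t_l'<0$, then $0\le t_l-t_l'\le t_j-t_j'+2\varepsilon\le4\varepsilon$.

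So $a$ defines an invariant function on aligned tuples, with Lipschitz constant at most $\Lambda=4\operatorname{Lip}(a)$. Extend it by $x\mapsto\inf_y\big(a(y)+\Lambda d(x,y)\big)$, where $y$ runs over aligned tuples. Then truncate at $\pm\sup|a|$ and alternate. $\square$

**Lemma 6.3.** *Let $c\in E$ with $\|c\|\le1$. After subtracting the coboundary of an element of $\mathcal B^{n-1}$ of norm at most $C$, we obtain a cocycle $c'$ on $X$ with the following properties.*

1. *$|c'|_\infty\le C$, and $c'$ vanishes on aligned tuples.*
2. *For each $R\ge2$, $c'$ has a continuous invariant primitive $b_R$ on $X$ that satisfies $|b_R|_R\le R^C$ and vanishes on aligned tuples of diameter at most $R$.*

*Proof.* Alternation is boundedly homotopic to the identity, so we may assume that $c$ is alternating.

*Step 1: a local bound.* Since $H_c^n(G)$ is finite dimensional, the coboundary map into degree $n$ has closed range in the Fréchet space of continuous invariant cochains. By the open mapping theorem, $Mc=\delta b_0$, where $b_0$ is continuous, invariant and bounded by $C$ on tuples of diameter at most $5$. We may take $b_0$ alternating. Then $c_1=M^2c$ and $b_1=Mb_0$ satisfy $\delta b_1=c_1$ and $|c_1|_\infty+|b_1|_3\le C$.

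*Step 2: the cocycle on lines.* Let $\mathfrak m$ be an $\mathrm{Isom}(\mathbb R)$-invariant mean on $\ell^\infty(\mathbb R)$. Put
$$a(t_1,\dots,t_n)=\mathfrak m\big(t\mapsto(c_1)_{\mathbb R}(t,t_1,\dots,t_n)\big).$$
Then $\delta a=(c_1)_{\mathbb R}$ and $|a|_\infty\le C$. The cocycle $c'=c_1-\delta\hat a$ satisfies (1). Its primitive $b_2=b_1-\hat a$ has $|b_2|_3\le C$.

*Step 3: the primitive on lines.* The cochain $z=(b_2)_{\mathbb R}$ is an alternating invariant cocycle of degree $n-1$. If $n=2$, reflection invariance forces $z=0$, and we put $b_3=b_2$.

Suppose $n\ge3$. Let $\phi_\tau(t)=\tau+\lfloor t-\tau\rfloor$, and put
$$e=-\int_0^1z\circ P_{\phi_\tau}\,d\tau .$$
On a tuple of diameter at most $1$, the map $\phi_\tau$ takes at most two values. Since $z$ is alternating, the prism identity gives $\delta e=z$ on such tuples.

The cochain $e$ is translation invariant. It satisfies $|e|_2\le C$, because moving a tuple by $\varepsilon$ changes its image under $\phi_\tau$ only for a set of $\tau$ of measure at most $n\varepsilon$. Alternate $e$ and average it with its reflection. Then multiply it by a Lipschitz function of the diameter that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Put $b_3=b_2-\delta\hat e$.

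In both cases, $\delta b_3=c'$, $|b_3|_1\le C$, and $b_3$ vanishes on aligned tuples of diameter at most $1$.

*Step 4: subdivision.* Define $\mathrm{bar}(x_0)=x_0$. Let $\mathrm{bar}(x_0,\dots,x_k)$ be the point at fraction $1/(k+1)$ of the way from $\mathrm{bar}(x_0,\dots,x_{k-1})$ to $x_k$. By convexity of the metric, this equivariant map is $1$-Lipschitz and satisfies
$$d(y,\mathrm{bar}(x))\le\frac1{k+1}\sum_id(y,x_i).$$
With $*$ denoting the cone, the usual formulas
$$Sx=\mathrm{bar}(x)*S\partial x,\qquad Tx=\mathrm{bar}(x)*(x-T\partial x)$$
define barycentric subdivision and a homotopy with $\partial T+T\partial=\mathrm{id}-S$. Here $S=\mathrm{id}$ and $T=0$ in degree zero. Both operators preserve aligned chains. In degree $n-1$, the operator $S$ multiplies diameters by at most $(n-1)/n$.

Choose $j\le C\log R$ with $R((n-1)/n)^j\le1$, and set
$$b_R=b_3\circ S^j+c'\circ\sum_{i<j}TS^i .$$
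Then $\delta b_R=c'$, and $b_R$ vanishes on aligned tuples of diameter at most $R$. The formula has at most $C^j$ terms, and each vertex in it is a $1$-Lipschitz function of the original tuple. Hence $|b_R|_R\le R^C$. $\square$

### 6.2. Small or almost aligned simplices

Let $r\ge1$ be a parameter. Define a simplicial complex $Z_N$ with vertex set $G$. Its simplices are the finite sets that either have diameter less than $Nr$, or lie in the open $Ne^{-r}$-neighbourhood of a geodesic line. We use ordered chains, and write $Z_N|F$ for the full subcomplex on a set $F$.

**Lemma 6.4.** *For every $N$ there is $N'\ge N$, independent of $r$, with the following property. Every nonempty $F\subset G$ with $|F|\le N$ lies in a set $F'$ with $|F'|\le N'$ such that the inclusion $Z_N|F\to Z_{N'}|F'$ is zero on reduced integral homology.*

*Proof.* In this proof, constants may depend on $N$ but not on $r$.

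By Gromov's tree approximation [GH, Chapter 2], there is a map $f$ from $F$ to a finite metric tree $Y$ that preserves distances up to an additive constant. We may assume that $f(F)$ spans $Y$. Take as nodes the points of $f(F)$ and the branch points. There are at most $2N$ nodes. Put $\ell=Nr+C_0$, with $C_0$ a sufficiently large constant. On each edge of length greater than $2\ell$, mark the two points at distance $\ell$ from its ends.

For each marked point $p$, choose $x,y\in F$ whose images are separated by $p$. Let $\hat p\in[x,y]\subset X$ be the point at distance $d_Y(fx,p)$ from $x$. Hyperbolicity gives, for all $w\in X$,
$$d(w,\hat p)=\max\{d(w,x)-d(x,\hat p),\ d(w,y)-d(y,\hat p)\}+O(1),$$
and the same formula holds exactly in a tree. Let $F'$ consist of $F$ and of distinct new lifts to $G$ of the points $\hat p$. Extend $f$ by $f(\hat p)=p$. Apply the formula first to $w\in F$ and then to the new points. It shows that $f:F'\to Y$ still preserves distances up to $O(1)$.

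We claim that
$$d(\hat p,[x',y'])\le Ce^{-r}\quad\text{whenever $x',y'\in F$ have images separated by $p$.} \tag{10}$$
Say $x'$ is on the same side as $x$. The Gromov products $(x|x')_{\hat p}$ and $(y|y')_{\hat p}$ are at least $\ell-C$. In a CAT($-1$) space, the angle $\vartheta$ at a vertex $v$ of a triangle $vab$ satisfies
$$\sin(\vartheta/2)\le e^{-(a|b)_v},\qquad\sin(\vartheta/2)\,\cosh d(v,[a,b])\le1 .$$
Both inequalities follow by comparison with the hyperbolic plane. Since $\angle_{\hat p}(x,y)=\pi$, the first gives $\angle_{\hat p}(x',y')\ge\pi-Ce^{-\ell}$. The second then gives (10).

For nonempty $\tau\subset F$, let $\tau^+$ consist of $\tau$ and of all $\hat p$ such that $p$ lies in the convex hull of $f(\tau)$. If $\tau$ is a simplex of $Z_N$, then $\tau^+$ is a simplex of $Z_{N'}$ for a suitable $N'$. Indeed, if $\tau$ has diameter less than $Nr$, then $\tau^+=\tau$. If $\tau$ is close to a line, use (10) and the convexity of the distance to that line.

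Cut $Y$ at the marked points into closed pieces. The preimage in $F'$ of each piece is a simplex of $Z_{N'}$, after increasing $N'$. For the middle segment of an edge, the preimage is a pair, which is aligned. Every other piece has diameter at most $Cr$.

Let $W(\tau)$ be the union of the full simplices on the sets $\tau^+\cap f^{-1}(Y')$, where $Y'$ runs over the pieces that meet the convex hull of $f(\tau)$. These simplices are nonempty and are glued along single vertices in the pattern of a tree. So $W(\tau)$ is contractible. It also increases with $\tau$.

By the acyclic carrier theorem, there is an augmentation preserving chain map from $Z_N|F$ to $W(F)$ carried by $W$. Both this map and the inclusion are carried by the full simplices on the sets $\tau^+$. They are therefore chain homotopic in $Z_{N'}|F'$. Since $W(F)$ is contractible, the lemma follows. $\square$

**Lemma 6.5.** *There is $N$ with the following property. For every $r\ge1$ there are equivariant operators $\Psi$ and $\Theta$ on the chains on $G$ of degree at most $n$, of norm at most $N$, such that*
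$$\partial\Psi=\Psi\partial,\qquad\mathrm{id}-\Psi=\partial\Theta+\Theta\partial,$$
*and $\Psi$ takes values in chains on $Z_N$. Composition with $\Psi$ or $\Theta$ preserves Borel cochains.*

*Proof.* Fix a countable dense subset $\mathcal D\subset G$ containing the identity. We construct $\Psi$ by induction on the degree, starting with the identity in degree zero. For $\sigma=(g_0,\dots,g_k)$, the chain $\Psi\sigma$ will be integral, with vertices of the form $g_id$ for $d\in\mathcal D$. It will be given by a fixed formula on each part of a countable invariant Borel partition of $G^{k+1}$.

By induction, $\Psi\partial\sigma$ is a reduced integral cycle of bounded norm in some $Z_N$. It has boundedly many vertices. After increasing $N$, Lemma 6.4 shows that it bounds in a subcomplex of $Z_{N'}$ with at most $N'$ vertices. Up to isomorphism, there are only finitely many such complexes and cycles. So it has a filling of norm at most some $N''$ that is independent of $r$ and $\sigma$.

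The conditions defining $Z_{N'}$ are open, so the new vertices can be moved into $g_0\mathcal D$. Enumerate the countably many formal integral combinations, of norm at most $N''$, of tuples of symbols $g_id$. Let $\Psi\sigma$ be the first one that is supported in $Z_{N'}$ and has boundary $\Psi\partial\sigma$. These conditions on $\sigma$ are Borel and invariant, which completes the induction.

Finally, put $\Theta=0$ in degree zero and $\Theta\sigma=g_0*(\sigma-\Psi\sigma-\Theta\partial\sigma)$ in higher degrees. Take $N$ larger than all the resulting constants. $\square$

### 6.3. Proof of Proposition 6.1

Assume $\|c\|\le1$, and let $c'$ be as in Lemma 6.3. Take $N$ from Lemma 6.5. Put $R=Nr+2$ and $\varepsilon=Ne^{-r}$, with $r$ large enough that $\varepsilon\le1$. Let $u\in\mathcal B^{n-1}$ equal $b_R$ on tuples of diameter less than $Nr$, and $0$ elsewhere.

Consider an $n$-simplex of $Z_N$. If its diameter is less than $Nr$, then $c'-\delta u$ vanishes on it. Otherwise it is within $\varepsilon$ of an aligned tuple, so $|c'|\le C\varepsilon$ on it. Each of its faces of diameter less than $Nr$ is within $\varepsilon$ of an aligned tuple of diameter at most $R$. Hence $|u|\le R^C\varepsilon$ on every face. It follows that
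$$\|(c'-\delta u)\circ\Psi\|\le C\,(Nr+2)^C\,e^{-r}.$$
Fix $r$, depending only on $G$ and $n$, so that the right side is at most $1/2$. We have
$$c'=(c'-\delta u)\circ\Psi+\delta\big(u\circ\Psi+c'\circ\Theta\big),$$
and the norm of $u\circ\Psi+c'\circ\Theta$ is bounded in terms of $G$ and $n$. This proves Proposition 6.1 and Theorem C. $\square$

## References

- [BBI] M. Bucher, M. Burger, A. Iozzi, *The bounded Borel class and complex representations of 3-manifold groups*, arXiv (2014); Duke Math. J. 167 (2018).
- [BM] M. Burger, N. Monod, *Bounded cohomology of lattices in higher rank Lie groups*, J. Eur. Math. Soc. 1 (1999).
- [Bo1] A. Borel, *Compact Clifford–Klein forms of symmetric spaces*, Topology 2 (1963).
- [Bo2] A. Borel, *Stable real cohomology of arithmetic groups*, Ann. Sci. École Norm. Sup. 7 (1974).
- [Bou] N. Bourbaki, *Groupes et algèbres de Lie*, Chapitres VII–VIII.
- [BS] M. Bucher, A. Savini, *Continuous cochains on Furstenberg boundaries and injectivity of the comparison map*, arXiv:2510.05333.
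- [Bu] M. Bucher-Karlsson, *Simplicial volume of locally symmetric spaces covered by* $\mathrm{SL}_3\mathbb R/\mathrm{SO}(3)$, Geom. Dedicata 125 (2007).
- [BuM] M. Bucher, N. Monod, *The bounded cohomology of* $\mathrm{SL}_2$ *over local fields and S-arithmetic groups*, IMRN (2019).
- [BW] A. Borel, N. Wallach, *Continuous cohomology, discrete subgroups, and representations of reductive groups*, 2nd ed., AMS, 2000.
- [CGR] S. Charlton, H. Gangl, D. Radchenko, *Explicit formulas for Grassmannian polylogarithms*, arXiv:1909.13869.
- [DM] C. De la Cruz Mengual, *The degree-three bounded cohomology of complex Lie groups of classical type*, arXiv:2304.00607.
- [Du] J. Dupont, *Bounds for characteristic numbers of flat bundles*, in Lecture Notes in Math. 763, Springer, 1979.
- [GCQ] S. Gu, Y. Cheng, W. Qi, *The fourth continuous bounded cohomology of the complex symplectic group*, arXiv:2609.16848.
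- [GH] É. Ghys, P. de la Harpe (eds.), *Sur les groupes hyperboliques d'après Mikhael Gromov*, Birkhäuser, 1990.
- [GHV] W. Greub, S. Halperin, R. Vanstone, *Connections, curvature, and cohomology*, Vol. III, Academic Press, 1976.
- [Go1] A. Goncharov, *Geometry of configurations, polylogarithms, and motivic cohomology*, Adv. Math. 114 (1995).
- [Go2] A. Goncharov, *Deninger's conjecture on L-functions of elliptic curves at* $s=3$, J. Math. Sci. 81 (1996), Appendix.
- [Gr] M. Gromov, *Volume and bounded cohomology*, Publ. Math. IHÉS 56 (1982).
- [Ha] N. Hamida, *Description explicite du régulateur de Borel*, C. R. Acad. Sci. Paris 330 (2000).
- [HO1] T. Hartnick, A. Ott, *Surjectivity of the comparison map in bounded cohomology for Hermitian Lie groups*, IMRN (2012); arXiv:0905.3395.
- [HO2] T. Hartnick, A. Ott, *Bounded cohomology via partial differential equations, I*, Geom. Topol. 19 (2015).
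- [LS] J.-F. Lafont, B. Schmidt, *Simplicial volume of closed locally symmetric spaces of non-compact type*, Acta Math. 197 (2006).
- [LW] J.-F. Lafont, S. Wang, *Barycentric straightening and bounded cohomology*, J. Eur. Math. Soc. 21 (2019).
- [M1] N. Monod, *Continuous bounded cohomology of locally compact groups*, Lecture Notes in Math. 1758, Springer, 2001.
- [M2] N. Monod, *An invitation to bounded cohomology*, Proc. ICM 2006, Vol. II.
- [M3] N. Monod, *Flatmates and the bounded cohomology of algebraic groups*, arXiv (2024).
- [Pi] H. Pieters, *The boundary model for the continuous cohomology of* $\mathrm{Isom}^+(\mathbb H^n)$, arXiv:1507.04915.
- [Sa] R. Savage, *The space of positive definite matrices and Gromov's invariant*, Trans. Amer. Math. Soc. 274 (1982).
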